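\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\title{Optimality of the Brjuno Condition for\\ Analytic Area-Preserving Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

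\begin{document}
\maketitle

\begin{abstract}
We study the linearization of real analytic area-preserving maps at an elliptic fixed point with irrational rotation number $\alpha$. By a theorem of R\"ussmann, formal linearizability implies analytic linearizability when $\alpha$ is a Brjuno number. We prove that this fails for every other $\alpha$. The counterexample is an analytic pseudo-rotation of the closed disc, arbitrarily close to the rotation on a given complex polydisc. It is conjugate to the rotation by a nowhere analytic diffeomorphism, which can be taken in any non-analytic Denjoy--Carleman class.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the linearization of real analytic area-preserving maps of the plane. We identify $\R^2$ with $\C$, denote by $\D$ the open unit disc, and write $R_\alpha(z)=e^{2\pi i\alpha}z$, where $\alpha$ is irrational. A germ
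\[
f(z)=R_\alpha(z)+O(|z|^2)
\]
is said to be formally, smoothly or analytically \emph{linearizable} if it is conjugate to $R_\alpha$ by a change of variables of the corresponding kind. An area-preserving germ is formally linearizable exactly when all its Birkhoff invariants vanish. A \emph{pseudo-rotation} is an area- and orientation-preserving diffeomorphism of $\Db$ whose only periodic point is the origin. The number $\alpha$ is a \emph{Brjuno number} if the denominators $q_n$ of its convergents satisfy
\[
\sum_{n}\frac{\log q_{n+1}}{q_n}<\infty .
\]

For holomorphic germs of one variable the role of this condition is completely understood: it guarantees linearizability by Brjuno's theorem, and Yoccoz \cite{Y} showed that it cannot be weakened. For real analytic area-preserving germs, R\"ussmann \cite{R} proved that under the Brjuno condition a formally linearizable germ is analytically linearizable. In particular, an analytic pseudo-rotation with Brjuno rotation number is an analytic rotation near its centre. This is an ingredient of the theorem of Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} that analytic pseudo-rotations are never topologically mixing.

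The question whether every analytic pseudo-rotation is analytically conjugate to a rotation is attributed to Birkhoff; see Herman \cite{He} and Fayad and Krikorian \cite[Question 4]{FK}. Berger \cite{B1,B2} answered it negatively by an analytic version of the Anosov--Katok method, and Delaporte \cite{D} obtained ergodic examples on the disc and the sphere. In these works the rotation number is produced by the construction, as the limit of a very rapidly convergent sequence of rationals.

The \emph{optimality problem} for R\"ussmann's theorem asks what happens in between. Suppose that $\alpha$ is any non-Brjuno number. Is there a real analytic area-preserving germ which is formally, but not analytically, conjugate to $R_\alpha$? To our knowledge this was open. Examples are available if one gives up reality or the preservation of area. The cotangent lift of a non-linearizable germ of one variable is a complex symplectic example. Non-conservative planar maps are treated by Chenciner, Sauzin, Sun and Wei \cite{CSSW}. Chen \cite{Ch} recently settled the analogous problem for hyperbolic Bishop surfaces, which concerns reversible maps.

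The difficulty lies in having both properties at once. A complex example can be built from Fourier modes of one sign, and then its Birkhoff invariants vanish automatically. A real map contains each mode together with its conjugate. Their interaction creates Birkhoff invariants, all of which have to be cancelled exactly, by a convergent perturbation, although the linearizing series diverges.

To state the result we need some notation. We embed the plane in $\C^2$ by $z\mapsto(z,\bar z)$, use the maximum norm on $\C^2$, and denote by $P_a$ the open polydisc of radius $a$. We fix a sequence of positive numbers $\cM=(\cM_n)_{n\ge0}$ with
\begin{equation}\label{eq:M}
\lim_{n\to\infty}(\cM_n/n!)^{1/n}=\infty ,
\end{equation}
and for $u\in C^\infty(\Db)$ we set
\[
\|u\|_{\cM}=\sup_{\beta}\ \sup_{\Db}\ |\partial^\beta u|/\cM_{|\beta|}.
\]
For example, if $\cM_n=n!\,(\log(n+2))^n$, the functions of finite norm lie in a quasi-analytic class contained in every non-analytic Gevrey class.

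\begin{Theorem}\label{Main}
Let $\alpha$ be an irrational number which is not a Brjuno number. Let $a\ge2$, $0<\varepsilon<1$, and let $\cM$ satisfy \eqref{eq:M}. Then there is a real analytic area-preserving diffeomorphism $f$ of $\Db$ with the following properties.
\begin{enumerate}
\item[(i)] The map $f$ extends holomorphically to $P_{a+1}$, and $|f-R_\alpha|<\varepsilon$ there.
\item[(ii)] There is a $C^\infty$ area-preserving diffeomorphism $h$ of $\Db$, fixing $0$, such that
\[
h\circ f=R_\alpha\circ h,\qquad \|h-\id\|_{\cM}+\|h^{-1}-\id\|_{\cM}<\varepsilon .
\]
In particular, $f$ is a pseudo-rotation and is formally linearizable at $0$.
\item[(iii)] Every point of $\Db$ is a limit of points of $\C^2$ whose forward orbit leaves $\overline{P_a}$. Consequently $f$ is not analytically linearizable at $0$, and $h$ is nowhere analytic.
\end{enumerate}
\end{Theorem}

Together with R\"ussmann's theorem this gives the exact arithmetic condition.

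\begin{Corollary}\label{Cor}
For an irrational number $\alpha$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\alpha$ is a Brjuno number.
\item[(b)] Every real analytic area-preserving germ which is formally conjugate to $R_\alpha$ is analytically conjugate to it.
\item[(c)] Every real analytic pseudo-rotation with rotation number $\alpha$ is analytically linearizable near the origin.
\end{enumerate}
\end{Corollary}

\begin{Remark}
Theorem \ref{Main} answers \cite[Question 4]{FK} negatively for each non-Brjuno number. This includes those with $\log q_{n+1}=o(q_n)$, for which the linear cohomological equation has no analytic obstruction besides the mean. The real dynamics of our examples is that of a rotation. We do not decide whether ergodic examples exist for every non-Brjuno number \cite[Question 5]{FK}, nor whether analytic pseudo-rotations with Diophantine rotation number are globally linearizable \cite[Question 6]{FK}.
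\end{Remark}

The proof keeps a complex example and its mirror image from interacting, by placing them over different values of the complexified action $r=zw$. The first lives over a thin horizontal strip in $\{\Im r>0\}$ and the second over the conjugate strip. To confine the example to its strip we conjugate it by a twist $(z,w)\mapsto(ze^{-\varphi(r)},we^{\varphi(r)})$. Along the sides of the strip $\Re\varphi$ is so negative that only the interior of a Siegel disc is seen. There the example is \emph{exactly} conjugate to the rotation and can be glued to it. Along the middle of the strip one sees beyond the Siegel disc. Since $\Re\varphi$ is harmonic, it must then be far larger at the ends of the strip. We therefore need univalent maps of $\D$ with a Siegel disc that is non-empty but arbitrarily small, and this is what the failure of the Brjuno condition provides.

Several of the tools are known. The one-dimensional maps come from Yoccoz's inverse renormalization \cite{Y}; see also P\'erez-Marco \cite{PM}. Localizing in the complexified action by means of twists, and gluing by a small change of the complex structure, are ideas used by Berger \cite{B1,B2}. The gluing lemma is a real symplectic version of Forstneri\v c's splitting lemma \cite{Fo}. We prove all the versions that we need.

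The paper has three further sections. In Sect.~\ref{Sec:prelim} we fix notation, prove the Splitting Lemma and recall some facts on univalent maps. In Sect.~\ref{Sec:1D} we construct the small Siegel discs (Proposition \ref{Siegel}). In Sect.~\ref{Sec:2D} we build the model map (Lemma \ref{Model}), glue it in (Lemma \ref{Iterative}), and prove Theorem \ref{Main} by repeating this over strips which converge to the real axis.

\section{Preliminaries}\label{Sec:prelim}

This section collects the tools for the two constructions which follow. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Real symplectic maps}

On $\C^2$ we set
\[
r=zw,\qquad \omega=\tfrac i2\,dz\wedge dw,\qquad \sigma(z,w)=(\bar w,\bar z),\qquad R(z,w)=(\lambda z,\lambda^{-1}w),
\]
where $\lambda=e^{2\pi i\alpha}$. The fixed set of $\sigma$ is the real plane. There $\omega$ is the area form, $r=|z|^2$ and $R=R_\alpha$. Note that $r\circ\sigma=\bar r$, and that $R$ is an isometry which commutes with $\sigma$ and preserves $r$.

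A holomorphic map is \emph{real} if it commutes with $\sigma$. A holomorphic function $G$ is \emph{real} if $G\circ\sigma=\overline G$. A holomorphic map $\gamma$ is \emph{exact} if $\gamma^*\theta-\theta$ is exact for one, hence for every, holomorphic primitive $\theta$ of $\omega$ on $\C^2$. Exact maps are symplectic, and their compositions and inverses are exact. The vector field $X_G$ is defined by $\omega(X_G,\cdot)=dG$. Its time-one map $\exp X_G$ is exact, and it is real if $G$ is real.

For a set $K\subset\C^2$ we write $K(s)$ for its open $s$-neighbourhood. If $u$ is holomorphic on $\Db(s)$, then Cauchy's inequalities and \eqref{eq:M} give
\begin{equation}\label{eq:Cauchy}
\|u\|_{\cM}\le \sup_{n}\frac{n!\,(C/s)^n}{\cM_n}\ \sup_{\Db(s)}|u|=C(s,\cM)\sup_{\Db(s)}|u| .
\end{equation}
So a series of holomorphic functions on shrinking neighbourhoods of $\Db$ converges in the norm $\|\cdot\|_{\cM}$ if its terms decay fast enough. This is the mechanism of inverse approximation lemmas, such as \cite[Proposition 2.2]{HP} for Gevrey classes.

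\subsection{The Splitting Lemma}

We use H\"ormander's theorem \cite{Ho} in the following form. On a bounded pseudoconvex domain, every $\bar\partial$-closed $(0,1)$-form $\xi\in L^2$ equals $\bar\partial u$ for some $u$ with $\|u\|_{L^2}\le C\|\xi\|_{L^2}$, where $C$ depends only on the diameter. Put $m=r(1-r)$.

\begin{Lemma}[Splitting Lemma]\label{Split}
Let $K_0,K_1$ be compact $\sigma$-invariant sets with union $\overline{P_b}$, such that $K_0\setminus K_1$ and $K_1\setminus K_0$ are at positive distance. Suppose that $m\neq0$ on $K=K_0\cap K_1$. Then for every sufficiently small $s_0>0$ there are $\varepsilon_0,C>0$ such that the following holds. If $\gamma$ is real and exact on $K(s_0)$, and $\varepsilon=\sup|\gamma-\id|<\varepsilon_0$, then there are injective real exact maps $A_j$ on $K_j(s_0/2)$, $j=0,1$, with
\[
|A_j-\id|\le C\varepsilon,\qquad \gamma\circ A_0=A_1\ \text{ on } K(s_0/2).
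\]
Moreover, $r\circ A_j=r$ on $\{m=0\}$.
\end{Lemma}

\begin{proof}
Take $s_0$ so small that $m\ne0$ on the closure of $K(s_0)$, and that there is a smooth function $\chi$ equal to $0$ on $(K_0\setminus K_1)(2s_0)$ and to $1$ on $(K_1\setminus K_0)(2s_0)$. For $s\le s_0$ we then have
\[
K_0(s)\cup K_1(s)=P_{b+s},\qquad K_0(s)\cap K_1(s)=K(s).
\]
Below, all radii lie in $[s_0/2,s_0]$, and the constants depend only on $K_0,K_1$ and $s_0$.

\step{Step 1. The linear problem.}
Let $G$ be real and bounded on $K(s)$. The form $(G/m)\bar\partial\chi$, extended by zero, is smooth and $\bar\partial$-closed on $P_{b+s}$. Write it as $\bar\partial u$ with $\|u\|_{L^2}\le C\sup|G|$, and put
\[
G_0=mu-\chi G\ \text{ on }K_0(s),\qquad G_1=mu+(1-\chi)G\ \text{ on }K_1(s).
\]
These functions are holomorphic and divisible by $m$, and $G_1-G_0=G$. Replacing $G_j$ by $\frac12(G_j+\overline{G_j\circ\sigma})$ makes them real. The mean value inequality gives $|G_j|\le C\delta^{-2}\sup|G|$ on $K_j(s-\delta)$.

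\step{Step 2. The Newton step.}
Let $\gamma=\id+X$ be real and exact on $K(s)$, with $|X|\le\varepsilon$. For the primitive $\theta=\frac12\omega(p,dp)$, $p\in\C^2$, we compute
\[
\gamma^*\theta-\theta=\omega(X,dp)+\tfrac12\omega(X,dX)+\tfrac12\,d\,\omega(p,X).
\]
Hence $\omega(X,dp)+\frac12\omega(X,dX)=dG$ for a holomorphic function $G$.

The components of $K(s-\delta)$ have bounded inner diameter. Indeed, they are unions of balls of radius $s-\delta\ge s_0/2$, and a shortest chain of such balls has a bounded number of members. We can therefore choose $G$ real, with
\[
|G|\le C\delta^{-1}\varepsilon,\qquad |X-X_G|\le C\delta^{-1}\varepsilon^2\qquad\text{on }K(s-\delta).
\]
Split $G$ as in Step 1 and set
\[
\gamma_+=\exp(-X_{G_1})\circ\gamma\circ\exp(X_{G_0}).
\]
The linear terms $X+X_{G_0}-X_{G_1}=X-X_G$ are of second order. So there is an absolute constant $\nu$ such that, when $C\delta^{-\nu}\varepsilon<1$, the map $\gamma_+$ is defined, real and exact on $K(s-6\delta)$, and
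\[
|\gamma_+-\id|\le C\delta^{-\nu}\varepsilon^2,\qquad |\exp(X_{G_j})-\id|\le C\delta^{-\nu}\varepsilon\ \text{ on }K_j(s-6\delta).
\]

\step{Step 3. Convergence.}
Iterate with $\delta_n=2^{-n}s_0/48$, $n\ge0$. The total loss of radius is $s_0/4$, and for $\varepsilon$ small the errors tend to zero super-exponentially. The compositions $\exp(X_{G_j^{(0)}})\circ\exp(X_{G_j^{(1)}})\circ\cdots$ converge on $K_j(s_0/2)$ to maps $A_j$ with $\gamma\circ A_0=A_1$ and $|A_j-\id|\le C\varepsilon$. They are real and exact, and they are injective as symplectic limits of injective maps. The flow of a Hamiltonian divisible by $m$ preserves each of the curves $\{r=0\}$ and $\{r=1\}$, which gives the last assertion.
\end{proof}

\subsection{Univalent maps}

Let $\cS(\alpha)$ be the set of injective holomorphic maps $g:\D\to\C$ with $g(0)=0$ and $g'(0)=e^{2\pi i\alpha}$. A point of $\D$ \emph{escapes} if its forward orbit leaves $\D$. We set
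\[
\varrho(g)=\sup\{t\in[0,1]:\ \text{no point of }\{|v|<t\}\text{ escapes}\}.
\]
The map $v\mapsto\overline{g(\bar v)}$ belongs to $\cS(-\alpha)$ and has the same $\varrho$.

By Koebe's distortion theorem, a univalent function $u$ on $\{|v|<t\}$ with $u(0)=0$ and $u'(0)=1$ satisfies
\begin{equation}\label{eq:Koebe}
|u(v)/v-1|+|u'(v)-1|\le C|v|/t\qquad\text{for } |v|\le t/2,
\end{equation}
with an absolute constant $C$.

\begin{Lemma}\label{Univalent}
Let $g\in\cS(\alpha)$ and $\varrho=\varrho(g)>0$.
\begin{enumerate}
\item[(i)] If $|v|\le\varrho/2$, then $|g^n(v)|\le C|v|$ for all $n\ge0$.
\item[(ii)] There is a holomorphic function $\ell$ on $\{|v|<\varrho\}$ which satisfies \eqref{eq:Koebe} with $t=\varrho$, and $\ell\circ g=g'(0)\,\ell$ wherever both sides are defined.
\item[(iii)] Every fixed point $v_0\ne0$ of $g$ satisfies $\varrho\le C|v_0|$.
\item[(iv)] If $\varrho<t<1$, the circle $\{|v|=t\}$ contains an escaping point.
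\end{enumerate}
\end{Lemma}

\begin{proof}
The maps $g'(0)^{-n}g^n$ are univalent on $\{|v|<\varrho\}$, so they satisfy \eqref{eq:Koebe}. This gives (i). Any limit $\ell$ of their Ces\`aro means has the properties in (ii). If $v_0$ is a fixed point with $|v_0|<\varrho$, then $\ell(v_0)=0$, and (iii) follows from \eqref{eq:Koebe}. If no point of the circle $\{|v|=t\}$ escapes, then by induction and the maximum principle no point inside it escapes. This gives (iv).
\end{proof}

\section{One-dimensional Setting}\label{Sec:1D}

The arithmetic of $\alpha$ enters only through the following statement.

\begin{Proposition}\label{Siegel}
If $\alpha$ is irrational and is not a Brjuno number, then there are maps $g\in\cS(\alpha)$ with $\varrho(g)$ positive and arbitrarily small.
\end{Proposition}

Such maps arise when Yoccoz's construction of a non-linearizable germ \cite{Y} is stopped after finitely many steps. Since the positivity of $\varrho(g)$ is essential for us, we give a full proof.

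\subsection{The inverse renormalization step}

\begin{Lemma}\label{Inverse}
There is an absolute constant $C_*\ge1$ such that, for every irrational $\alpha\in(0,1)$ and every $k\in\cS(1/\alpha)$ with $\varrho(k)>0$, there is $g\in\cS(\alpha)$ with
\[
0<\varrho(g)\le C_*\,\alpha\,\varrho(k)^{\alpha}.
\]
\end{Lemma}

\begin{proof}
Put $L=1/\alpha>1$. All constants in this proof are absolute, and $\delta>0$ is a small absolute constant.

\step{Step 1. A commuting pair.}
In the coordinate $v=e^{2\pi i(W+iH)}$ the map $k$ lifts to $W\mapsto W+L+\psi(W)$, where $\psi$ is $1$-periodic. By \eqref{eq:Koebe} we can choose an absolute $H>3$ such that
\[
|\psi^{(j)}(W)|\le\delta e^{-2\pi\Im W}\qquad\text{for }\Im W\ge-2,\quad 0\le j\le3 .
\]
Let $\kappa:\R\to[0,1]$ be a smooth function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Set
\[
\tilde\psi(W)=\kappa(\Im W)\psi(W),\qquad G(W)=W+L+\tilde\psi(W).
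\]
Then $G$ is a diffeomorphism of $\C$ which commutes with integer translations and is $C\delta$-close in $C^1$ to the translation by $L$. It is holomorphic outside the band $-1\le\Im W\le0$, and it lifts $k$ on $\{\Im W\ge0\}$.

\step{Step 2. Straightening $G$.}
Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. For $-1/4\le\Re W\le L$ put
\[
\Theta(W)=W+\beta(\Re W-L+1)\,\tilde\psi(W-L).
\]
This map is the identity for $\Re W\le L-3/4$, and it equals $G(W-L)$ for $\Re W\ge L-1/4$. It sends the strip $0\le\Re W\le L$ diffeomorphically onto the region between $i\R$ and $G(i\R)$, which is a fundamental domain of $G$. Hence it extends to a diffeomorphism of $\C$ with $\Theta(W+L)=G(\Theta(W))$. On $\{|\Re W|\le4L\}$ we have $|\Theta-\id|\le C\delta$, and $\Theta-\id\to0$ there as $\Im W\to+\infty$.

Let $\mu_\Theta=\bar\partial\Theta/\partial\Theta$. Define $\mu=\kappa(\Im W-1)\mu_\Theta$ on $0\le\Re W\le L$, and extend it $L$-periodically. It is smooth and supported in $Q+L\Z$, where
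\[
Q=\{L-3/4\le\Re W\le L-1/4,\ \Im W\ge0\}.
\]
Since $G$ is holomorphic outside the band, $\mu=\mu_\Theta$ on
\[
E=\{|\Im W|>2,\ |\Re W|<4L\}\ \cup\ \{-1/4<\Re W<L-3/4\}.
\]

For $L$-periodic functions $u$ supported in $Q+L\Z$, let $\|u\|$ be the H\"older $C^{1/2}$ norm of $e^{\Im W}u$, and let
\[
\mathcal Cu(W)=\frac1L\iint_Q\cot\frac{\pi(W-\xi)}L\ u(\xi)\,dA(\xi).
\]
Near the diagonal the kernel is $1/(\pi(W-\xi))$ plus a bounded holomorphic function. Away from $W-\xi\in L\Z$ it is bounded together with its derivatives. Both bounds are uniform in $L\ge1$. Thus $\bar\partial\mathcal Cu=u$, the H\"older estimate for the Cauchy transform gives $\|\mathcal Cu\|_{C^{1,1/2}(\C)}\le C\|u\|$, and $\mathcal Cu$ has a limit as $\Im W\to+\infty$.

Since $\|\mu\|\le C\delta$, the equation $u=\mu(1+\partial\mathcal Cu)$ has a solution with $\|u\|\le C\delta$. The map $\chi=\id+\mathcal Cu$ is then a diffeomorphism with Beltrami coefficient $\mu$, and it commutes with the translation by $L$. Consequently $\Psi=\chi\circ\Theta^{-1}$ is holomorphic on $\Theta(E)$, and
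\begin{equation}\label{eq:Psi}
\Psi\circ G=\Psi+L,\qquad |\Psi(W)-W|\le C\delta<1/4\quad\text{for }|\Re W|\le3L .
\end{equation}

\step{Step 3. The new map.}
Let $F(\zeta)=\Psi(\Psi^{-1}(\zeta)-1)$. This homeomorphism commutes with the translation by $L$ and satisfies $|F(\zeta)-\zeta|\le2$. Also $F(\zeta)-\zeta\to-1$ as $\Im\zeta\to+\infty$.

Suppose that $0\le\Re\zeta\le L$ and $\operatorname{dist}(\zeta,L\Z)>5$. Then either $|\Im\zeta|>3$ or $4<\Re\zeta<L-4$. In both cases $\Psi^{-1}(\zeta)$ and $\Psi^{-1}(\zeta)-1$ belong to $\Theta(E)$. So $F$ is holomorphic wherever $\operatorname{dist}(\zeta,L\Z)>5$.

We identify $(\C/L\Z)\cup\{\pm i\infty\}$ with the Riemann sphere by
\[
y(\zeta)=\frac{B\alpha}{e^{-2\pi i\alpha\zeta}-1},\qquad B=e^{20\pi}.
\]
Thus $y(+i\infty)=0$ and $y(-i\infty)=-B\alpha$. Since $e^{20\pi\alpha}-1\le B\alpha$,
\begin{equation}\label{eq:hole}
\operatorname{dist}(\zeta,L\Z)\le10\quad\Longrightarrow\quad |y(\zeta)|\ge1 .
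\end{equation}
It follows that $F$ induces an injective holomorphic map $g:\D\to\C$; the singularities at $0$ and $-B\alpha$ are removable. Its multiplier at $0$ is $e^{-2\pi i\alpha}$. By the symmetry between $\cS(\alpha)$ and $\cS(-\alpha)$, it is enough to estimate $\varrho(g)$ for this $g$.

\step{Step 4. Estimates of $\varrho(g)$.}
For all integers $n$ and $j$,
\begin{equation}\label{eq:orbits}
F^n(\Psi(W))=\Psi(W-n)\equiv\Psi(G^j(W)-n)\pmod L .
\end{equation}
Let $-1\le\Re W\le L+1$. For each $n\ge0$ there is $j\ge0$ with $-1\le\Re G^j(W)-n\le L+1$. If $\Im W$ is large, then all the $G^j(W)$, $j\ge0$, have large imaginary part, by Lemma \ref{Univalent}(i) applied to $k$. By \eqref{eq:Psi} and \eqref{eq:orbits}, so do all the $F^n(\Psi(W))$, $n\ge0$. Hence $\varrho(g)>0$.

If $B\alpha<1$, then $-B\alpha$ is a fixed point of $g$ in $\D$. So Lemma \ref{Univalent}(iii), or the trivial bound $\varrho(g)\le1$, gives $\varrho(g)\le C\alpha$ in all cases. Write $\varrho(k)=e^{-2\pi(\tau+H)}$. If $\tau\le L+3$, then $\varrho(k)^\alpha\ge e^{-2\pi(4+H)}$, and the required bound follows.

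Suppose that $\tau>L+3$. There is a point $W$ with $0\le\Re W\le1$ and $\Im W>\tau-1$ which represents an escaping point of $k$. Let $j$ be the first index with $\Im G^j(W)<0$, and choose $n\ge0$ with $0\le\Re G^j(W)-n\le1$. By \eqref{eq:Psi} and \eqref{eq:orbits}, $F^n(\Psi(W))$ is within distance $3$ of $L\Z$. By \eqref{eq:hole}, the point $y(\Psi(W))$ either lies outside $\D$ or escapes under $g$. Since $\Im\Psi(W)>\tau-2>L$, we get
\[
\varrho(g)\le|y(\Psi(W))|\le2B\alpha\,e^{-2\pi\alpha(\tau-2)}\le C\alpha\,\varrho(k)^\alpha .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{Siegel}}

Let $\alpha_0=\{\alpha\}$ and $\alpha_{j+1}=\{1/\alpha_j\}$, where $\{\cdot\}$ is the fractional part. Put $\beta_{-1}=1$ and $\beta_j=\alpha_0\cdots\alpha_j$. Since $\alpha_j\alpha_{j+1}<1/2$, we have $\sum_{j\ge0}\beta_{j-1}\le4$. It is classical that $\alpha$ is a Brjuno number if and only if $\sum_{j\ge0}\beta_{j-1}\log(1/\alpha_j)<\infty$; see \cite{Y,MMY}.

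Start from the rotation in $\cS(\alpha_n)$, for which $\varrho=1$, and apply Lemma \ref{Inverse} $n$ times. We obtain $g\in\cS(\alpha)$ with
\[
-\infty<\log\varrho(g)\le4\log C_*-\sum_{j<n}\beta_{j-1}\log(1/\alpha_j).
\]
The right-hand side tends to $-\infty$ with $n$. \qed

\section{Symplectic Setting}\label{Sec:2D}

From now on $\alpha$ is a fixed non-Brjuno number. We first construct a complex symplectic map which is close to $R$, has escaping orbits over a thin strip of values of $r$, and is conjugate to $R$ over the sides of that strip. We then glue this map and its mirror image into a given real map, and iterate.

\subsection{The model map}

For $d>0$ the sides of the strip are
\[
\Sigma_d=\{(z,w):\ 8d/3<|\Im r-6d|<16d/3\}.
\]

\begin{Lemma}\label{Model}
Fix $b\ge2$ and $0<d<1/12$. There are exact maps $F_n$ on $P_b$ and $\Lambda_n$ on $P_b\cap\Sigma_d$, $n\ge1$, with the following properties.
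\begin{enumerate}
\item[(i)] $F_n\to R$ and $\Lambda_n\to\id$ uniformly as $n\to\infty$.
\item[(ii)] $\Lambda_n(F_n(p))=R(\Lambda_n(p))$ whenever $p$ and $F_n(p)$ lie in $P_b\cap\Sigma_d$.
\item[(iii)] For every $c\in[0,1]$ there is a point $p$ with $r(p)=c+6id$, within distance $8\sqrt d$ of the real circle $\{|z|^2=c\}$, whose forward $F_n$-orbit leaves $P_b$. Until it leaves, this orbit satisfies $2d<\Im r<10d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The Brjuno condition is invariant under $\alpha\mapsto-\alpha$. By Proposition \ref{Siegel} there are maps $g\in\cS(-\alpha)$ with $\varrho(g)=e^{-S}$, for a sequence of values $S\to\infty$. Let $\ell$ be as in Lemma \ref{Univalent}(ii). We drop the index $n$ and discard finitely many terms when needed. Constants may depend on $b$ and $d$, but not on $S$.

\step{Step 1. The twist.}
Put
\[
\varphi(r)=M\cosh\frac{\pi(r-6id)}{4d}-S,\qquad M=\frac{S}{2\Gamma},
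\]
where $\Gamma$ is the maximum modulus of the hyperbolic cosine above on $\{|r|\le b^2+1\}$. On this disc $\Re\varphi\le-S/2$ and $|\varphi'|\le CS$. Moreover,
\[
\Re\varphi=M\cosh\frac{\pi\Re r}{4d}\,\cos\frac{\pi(\Im r-6d)}{4d}-S .
\]
Hence $\Re\varphi\le-S-M/2$ on $\Sigma_d$, and $\Re\varphi\ge-S+M$ on $\{\Im r=6d\}$.

The twist $T(z,w)=(ze^{-\varphi(r)},we^{\varphi(r)})$ is an automorphism of $\C^2$ which commutes with $R$. It is exact, because $T^*(z\,dw)=z\,dw+r\varphi'(r)\,dr$. Its second component $v=we^{\varphi(r)}$ satisfies
\begin{equation}\label{eq:v}
|v|\le be^{-S/2}\ \text{ on }P_b,\qquad |v|\le be^{-M/2}\varrho(g)\ \text{ on }P_b\cap\Sigma_d .
\end{equation}

\step{Step 2. The maps.}
The cotangent lift of a function $u$ of one variable is $\hat u(z,w)=(z/u'(w),u(w))$. It preserves $z\,dw$, and taking lifts respects composition. For $u^\sharp=T^{-1}\circ\hat u\circ T$ we find
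\[
u^\sharp(z,w)=\Big(\frac{z}{u'(v)}\,e^{\varphi(r^\sharp)-\varphi(r)},\ \ w\,\frac{u(v)}{v}\,e^{\varphi(r)-\varphi(r^\sharp)}\Big),
\qquad r^\sharp=r\,\frac{u(v)}{v\,u'(v)} .
\]
Let $F=g^\sharp$ and $\Lambda=\ell^\sharp$. These maps are exact. From \eqref{eq:Koebe} and \eqref{eq:v} we obtain
\[
|F-R|\le CSe^{-S/2}\ \text{ on }P_b,\qquad |\Lambda-\id|\le CSe^{-M/2}\ \text{ on }P_b\cap\Sigma_d .
\]
Since $M$ is a fixed multiple of $S$, this proves (i). The map $R$ is the cotangent lift of $w\mapsto\lambda^{-1}w$, so (ii) follows from $\ell\circ g=\lambda^{-1}\ell$.

\step{Step 3. Escaping orbits.}
Consider the points with $r=c+6id$ and $|z|=|w|=|r|^{1/2}$. For them $|z-\bar w|\le2\sqrt{6d}$ and $0\le|w|-\sqrt c\le\sqrt{6d}$. So they lie within $8\sqrt d$ of the real circle $\{|z|^2=c\}$.

As $\arg w$ varies, $v$ describes a circle about $0$ of radius at least $\sqrt{6d}\,e^{M}\varrho(g)>\varrho(g)$ and less than $1$. By Lemma \ref{Univalent}(iv), one of these points, $p$, is such that $v(p)$ escapes under $g$. We have $v\circ F=g\circ v$ and $|v|<1$ on $P_b$. Therefore the orbit $p_j=F^j(p)$ cannot remain in $P_b$.

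For large $S$ we have $|r\circ F-r|<d/10$ and $|r\circ\Lambda-r|<d/10$. Suppose that $p_0,\dots,p_j\in P_b$, and that $j$ is the first index with $|\Im r(p_j)-6d|\ge4d$. Let $l<j$ be the last index with $|\Im r(p_l)-6d|\le3d$. Then $p_l,\dots,p_j$ lie in $\Sigma_d$. By (ii), $r\circ\Lambda$ takes the same value at all of them, so $|r(p_j)-r(p_l)|<d/5$. This is a contradiction, and (iii) follows.
\end{proof}

\subsection{The Iterative Lemma}

At each stage we need a real map which is conjugate to $R$ near the whole hypersurface of real actions, and not just near the real disc. The conjugacy is kept on a larger polydisc than the map, so that each step costs only an arbitrarily small loss of radius.

\begin{Definition}
Let $t>2$. A pair $(f,\Phi)$ is \emph{$t$-admissible} if the following hold.
\begin{enumerate}
\item[(A1)] $f:P_t\to\C^2$ is real and symplectic, and $\sup|f-R|<1$.
\item[(A2)] $\Phi$ is an injective real exact map on an open $\sigma$-invariant set $\cW\subset P_{t+2}$, and $\sup|\Phi-\id|<1$.
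\item[(A3)] $\cW$ contains $\Db$ and $P_{t+2}\cap\{m=0\}$. We have $\Phi(\Db)=\Db$, and $r\circ\Phi=r$ on $\{m=0\}$.
\item[(A4)] There is $e>0$ such that the function
\[
N=\min(|\Im r\circ\Phi|,\,e)\ \text{ on }\cW,\qquad N=e\ \text{ on }P_{t+2}\setminus\cW,
\]
is continuous, $N\circ f=N$ on $P_t$, and $\Phi\circ f=R\circ\Phi$ on $P_t\cap\{N<e\}$.
\end{enumerate}
\end{Definition}

The pair $(R,\id)$ is $t$-admissible. For every admissible pair, $N$ vanishes on $\Db$ and on $\{m=0\}$. In particular, $f=\Phi^{-1}\circ R\circ\Phi$ on $\Db$.

\begin{Lemma}[Iterative Lemma]\label{Iterative}
Let $(f,\Phi)$ be $t$-admissible, let $2\le a<t'<t$, and let $\eta>0$. Then there is a $t'$-admissible pair $(f_+,\Phi_+)$ such that
\begin{enumerate}
\item[(i)] $|f_+-f|<\eta$ on $P_{t'}$;
\item[(ii)] $\|\Phi_+-\Phi\|_{\cM}+\|\Phi_+^{-1}-\Phi^{-1}\|_{\cM}<\eta$;
\item[(iii)] for every $c\in[0,1]$ there is a point within distance $\eta$ of the real curve $\Phi^{-1}(\{|z|^2=c\})$ whose forward $f_+$-orbit leaves $\overline{P_a}$.
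\end{enumerate}
\end{Lemma}

\begin{proof}
We divide the proof into four steps.

\step{Step 1. The covering.}
Choose $0<d<\min(e,1)/12$ so small that $\Phi^{-1}$ is defined on the closed $8\sqrt d$-neighbourhood of $\Db$. We also require that it maps this neighbourhood into $P_{3/2}$, and sends points at distance at most $8\sqrt d$ to points at distance less than $\eta/2$.

Fix $t''\in(t',t)$ and put
\[
K_0=\overline{P_{t''+2}}\cap\{d\le N\le11d\},\qquad
K_1=\overline{P_{t''+2}}\cap\{N\le3d\ \text{ or }\ N\ge9d\}.
\]
By (A3) and (A4), these sets satisfy the hypotheses of Lemma \ref{Split}. The set $K_0\subset\cW$ is the disjoint union of two compact sets $K_0^{\pm}$, on which $\pm\Im r\circ\Phi>0$. They are exchanged by $\sigma$. Let $K_j'=K_j\cap\overline{P_{t''}}$. By (A1) and $N\circ f=N$,
\begin{equation}\label{eq:inv}
f(K_j')\subset K_j,\qquad j=0,1 .
\end{equation}

Take $F=F_n$ and $\Lambda=\Lambda_n$ from Lemma \ref{Model}, with this $d$ and with $b=t+3$. Note that $\Phi(\cW)\subset P_b$ and $\Phi(K_0^+\cap K_1)\subset\Sigma_d$. In the rest of the proof all neighbourhoods are independent of $n$, limits are taken as $n\to\infty$, and $n$ is as large as needed.

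\step{Step 2. The gluing.}
Define
\[
f_0=\Phi^{-1}\circ F\circ\Phi\ \text{ near }K_0^+\cap K_0',\qquad
\gamma=\Phi^{-1}\circ\Lambda\circ\Phi\ \text{ near }K_0^+\cap K_1 .
\]
Extend both maps to the mirror images of these sets by requiring that they commute with $\sigma$. Put $f_1=f$. By Lemma \ref{Model}(i) and (A4), the maps $f_0$ and $\gamma$ are well defined, and $f_0\to f$, $\gamma\to\id$ uniformly. The map $\gamma$ is real and exact. By Lemma \ref{Model}(ii),
\[
\gamma\circ f_0=f_1\circ\gamma\qquad\text{near }K_0'\cap K_1' .
\]

Lemma \ref{Split} gives real exact maps $A_j\to\id$ near $K_j$, with $\gamma\circ A_0=A_1$ near $K_0\cap K_1$. By \eqref{eq:inv}, the map $A_j^{-1}\circ f_j\circ A_j$ is defined near $K_j'$. Near $K_0'\cap K_1'$ we have
\[
A_1^{-1}\circ f_1\circ A_1=A_0^{-1}\circ\gamma^{-1}\circ f_1\circ\gamma\circ A_0=A_0^{-1}\circ f_0\circ A_0 .
\]
The two maps therefore define a real symplectic map $f_+$ near $\overline{P_{t''}}$. It tends to $f$ uniformly, which gives (i) and (A1).

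\step{Step 3. The new conjugacy.}
Put
\[
\cW_+=P_{t'+2}\cap\{N<d\}\subset K_1,\qquad \Phi_+=\Phi\circ A_1,\qquad e_+=d/2 .
\]
The set $\cW_+$ is relatively compact in $\cW$, so $\Phi_+\to\Phi$ uniformly on it, and (A2) holds. The map $A_1$ is real, is close to the identity, and preserves $\{r=0\}$ and $\{r=1\}$. Hence it preserves $\Db$, and (A3) holds. Moreover, $\Phi_+-\Phi$ and $\Phi_+^{-1}-\Phi^{-1}$ tend to zero on a fixed complex neighbourhood of $\Db$. So (ii) follows from \eqref{eq:Cauchy}.

Let $N_+$ be the function in (A4) defined by the new data. For large $n$,
\[
\big|\,|\Im r\circ\Phi_+|-N\big|<d/10\ \text{ on }\cW_+,\qquad |N\circ f_+-N|<d/10\ \text{ on }P_{t'} .
\]
The first inequality shows that $N_+=e_+$ wherever $N>3d/5$, so $N_+$ is continuous. Let $x\in P_{t'}$, and suppose that $N_+(x)<e_+$ or $N_+(f_+(x))<e_+$. By the two inequalities, both $x$ and $f_+(x)$ lie in $\cW_+$. Then
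\[
\Phi_+(f_+(x))=\Phi(f(A_1(x)))=R(\Phi_+(x)),
\]
and in particular $N_+(f_+(x))=N_+(x)$. In the remaining case both values of $N_+$ equal $e_+$. This proves (A4).

\step{Step 4. Escaping orbits.}
Let $\Xi=\Phi\circ A_0$, which is defined near $K_0^+$. On $K_0^+\cap\overline{P_a}$ we have $\Xi\circ f_+=F\circ\Xi$. Given $c$, take the point $p$ of Lemma \ref{Model}(iii), and put $x_0=A_0^{-1}(\Phi^{-1}(p))$. By the choice of $d$, this point belongs to $K_0^+\cap P_a$ and is within $\eta$ of $\Phi^{-1}(\{|z|^2=c\})$.

Suppose that the orbit $x_j=f_+^j(x_0)$ stays in $\overline{P_a}$. We claim that $x_j\in K_0^+$ and $\Xi(x_j)=F^j(p)\in P_b$ for all $j$. If this holds up to the index $j$, then $F^{j+1}(p)=\Xi(x_{j+1})\in P_b$. Lemma \ref{Model}(iii) gives $2d<\Im r(\Xi(x_{j+1}))<10d$. Since $A_0$ is close to the identity, it follows that $x_{j+1}\in K_0^+$, and the claim is proved. Thus the $F$-orbit of $p$ never leaves $P_b$, contrary to Lemma \ref{Model}(iii). This proves (iii).
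\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Let $t_k=a+1+2^{-k}$ and $(f^{(0)},\Phi_0)=(R,\id)$. Applying Lemma \ref{Iterative} repeatedly, with numbers $\eta_k\le2^{-k-1}\varepsilon$, we obtain $t_k$-admissible pairs $(f^{(k)},\Phi_k)$, $k\ge1$.

After the $k$-th step we select, for each $c\in\{0,1/k,\dots,1\}$, a point $x_{k,c}$ within $\eta_k$ of $\Phi_{k-1}^{-1}(\{|z|^2=c\})$ whose $f^{(k)}$-orbit leaves $\overline{P_a}$. Up to and including its first exit, this orbit is a finite subset of $P_{a+1}$. So the orbit of $x_{k,c}$ also leaves $\overline{P_a}$ under every map sufficiently close to $f^{(k)}$ on $P_{a+1}$. We choose the later $\eta_l$ so small that this applies to the limit
\[
f=\lim_{k\to\infty} f^{(k)} .
\]

The limit is a real symplectic map on $P_{a+1}$ with $|f-R|<\varepsilon$, which is (i). By Lemma \ref{Iterative}(ii), the maps $\Phi_k$ and $\Phi_k^{-1}$ converge on $\Db$ in the norm $\|\cdot\|_{\cM}$. Their limits $h$ and $h^{-1}$ are mutually inverse area-preserving diffeomorphisms of $\Db$. They fix $0$, since $r\circ\Phi_k(0)=0$, and they satisfy the estimate in (ii). Passing to the limit in $\Phi_k\circ f^{(k)}=R\circ\Phi_k$ gives $h\circ f=R_\alpha\circ h$. The Taylor series of $h$ at $0$ is a formal linearization of $f$. This proves (ii).

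Let $J\subset\Db$ be the set of limits of points of $\C^2$ whose $f$-orbit leaves $\overline{P_a}$. The set $J$ is closed, and $f(J)\subset J$. Because of the points $x_{k,c}$, it meets every curve $h^{-1}(\{|z|^2=c\})$, $c\in[0,1]$. Since $f$ is minimal on each of these curves, $J=\Db$.

Suppose that $f$ were analytically linearizable at $0$. The conjugacy would extend holomorphically, and the images of small polydiscs would be invariant neighbourhoods of $0$ in $P_a$. This contradicts $0\in J$.

Suppose finally that $h$ were analytic near some point. By the conjugacy equation and minimality, it would be analytic near the whole invariant curve $h^{-1}(C)$ through this point, where $C$ is a round circle or the origin. Then $h^{-1}$ would extend holomorphically to a neighbourhood of $C$ in $\C^2$. The set $C$ has arbitrarily small $R$-invariant neighbourhoods, and their images would be $f$-invariant. This again contradicts $J=\Db$, and the proof of (iii) is complete. \qed

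\subsection{Proof of Corollary \ref{Cor}}

The implication (a)$\Rightarrow$(b) is R\"ussmann's theorem \cite{R}.

If an analytic area-preserving germ has a non-zero Birkhoff invariant, then Moser's twist theorem gives invariant circles near $0$ with different rotation numbers. The Poincar\'e--Birkhoff theorem then gives periodic points other than $0$. Hence every analytic pseudo-rotation with rotation number $\alpha$ is formally linearizable, and (b) implies (c).

If (a) fails, the map of Theorem \ref{Main} shows that (c) fails. \qed

\begin{thebibliography}{99}

\bibitem{AFLXZ} A. Avila, B. Fayad, P. Le Calvez, D. Xu and Z. Zhang, \emph{On mixing diffeomorphisms of the disc}, Invent. Math. 220 (2020), 673--714.

\bibitem{B1} P. Berger, \emph{Analytic pseudo-rotations}, Ann. of Math. (2) 199 (2024); arXiv:2210.03438.

\bibitem{B2} P. Berger, \emph{Analytic pseudo-rotations II: a principle for spheres, disks and annuli}, preprint (2024).

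\bibitem{Ch} D. Chen, \emph{Sharpness of the Brjuno condition for hyperbolic Bishop surfaces}, arXiv:2611.30985.

\bibitem{CSSW} A. Chenciner, D. Sauzin, S. Sun and Q. Wei, \emph{Elliptic fixed points with an invariant foliation: some facts and more questions}, arXiv:2111.07714.

\bibitem{D} Y. Delaporte, \emph{Analytic pseudo-rotations displaying ergodicity or emergence on the sphere and disk}, arXiv:2507.13029.

\bibitem{FK} B. Fayad and R. Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018; arXiv:1809.10375.

\bibitem{Fo} F. Forstneri\v c, \emph{Noncritical holomorphic functions on Stein manifolds}, Acta Math. 191 (2003), 143--189.

\bibitem{He} M. Herman, \emph{Some open problems in dynamical systems}, Proc. ICM 1998, Doc. Math., Extra Vol. II, 797--808.

\bibitem{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965), 89--152.

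\bibitem{HP} X. Hou and G. Popov, \emph{Rigidity of the reducibility of Gevrey quasi-periodic cocycles on $U(n)$}, arXiv preprint (2013).

\bibitem{MMY} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{The Brjuno functions and their regularity properties}, Comm. Math. Phys. 186 (1997), 265--293.

\bibitem{PM} R. P\'erez-Marco, \emph{Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V.~I.~Arnold}, Ann. Sci. \'Ecole Norm. Sup. (4) 26 (1993), 565--644.

\bibitem{R} H. R\"ussmann, \emph{Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition}, Ergodic Theory Dynam. Systems 22 (2002), 1551--1573.

\bibitem{Y} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995), 3--88.

\end{thebibliography}
\end{document}
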